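\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\res}{res}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
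\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\gss}{\fg^{\mathrm{ss}}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\defn}[1]{\textit{#1}}

\begin{document}

\title[Finite bases for group representations]{Finite bases of identities for \\ finite dimensional representations of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An identity of a group representation is an element of the group algebra of a free group that acts by zero under every substitution. The finite basis problem for such identities was known to have a positive answer for representations of finite groups and for triangulable representations. We solve it for all finite dimensional representations in characteristic~0: every such representation, of any group, has a finite basis of identities, and so does every subvariety of the variety it generates. We deduce this from a noetherianity theorem for covariants of tuples of elements of a reductive group, regarded as functors on free groups.
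\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $K$ be a field and $F_\infty$ a free group of countable rank. An \defn{identity} of a group representation $\rho$ over $K$ is an element of $K[F_\infty]$ that acts by zero whenever the generators are replaced by elements of the group. The identities form a \defn{fully invariant ideal} $\Id(\rho)$, that is, a two-sided ideal stable under all endomorphisms of $F_\infty$. Such ideals correspond to varieties of group representations, whose theory was developed by Plotkin and his school \cite{Pl1,Pl2,Vo}. One says that $\rho$ is \defn{finitely based} if $\Id(\rho)$ is finitely generated as a fully invariant ideal.

A basic problem of this theory asks whether every finite dimensional representation is finitely based. Vovsi and Nguyen Hung Son proved this for representations of finite groups (see \cite{Vo}), and Krasilnikov \cite{Kr} for triangulable representations. As far as we know, the problem has remained open even for the standard representation of $\GL_n$ with $n$ arbitrary. Some hypothesis is needed: there are varieties of representations with no finite basis \cite{KK}, and the preprint \cite{MP} gives matrix groups whose group laws have no finite basis.

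The analogous problems in characteristic~0 were solved by Kemer \cite{Ke} for associative algebras and by Iltyakov \cite{Il} for finite dimensional representations of Lie algebras. Those proofs begin by linearizing. This is impossible for groups, since only group elements may be substituted for the variables.

\subsection{Main results}

Write $\Id(\GL_n)$ for the ideal of identities of the standard representation of $\GL_n(K)$.

\begin{theorem} \label{thm:main}
Let $K$ have characteristic~$0$ and let $n,r\ge1$. Every fully invariant ideal of $K[F_\infty]$ containing $\Id(\GL_n)^r$ is finitely generated as a fully invariant ideal.
\end{theorem}

\begin{corollary}
Over a field of characteristic~$0$, every finite dimensional representation of an arbitrary group is finitely based. So is every subvariety of the variety that it generates.
\end{corollary}

The proof gives no bound on the size of a basis, and it does not apply in positive characteristic.

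\subsection{Cuspidal covariants}

Let $G$ be a complex reductive group, possibly disconnected. Modules of covariants on $\Hom(F,G)$ define functors of the free group $F$. These are usually not noetherian. For $G=\mathbf{G}_m$, for instance, the regular functions form the functor $F\mapsto \bC[F^{\rm ab}]$, which at $F=\mathbf{Z}$ is the regular module of the multiplicative monoid of integers. In Definition~\ref{def:cusp} we introduce a vanishing condition, cuspidality, that removes this obstruction.

\begin{theorem} \label{thm:cusp}
Let $M$ be a covariant module for a complex reductive group and let $Q$ be a finite group. Then $\cO(\Hom(-,Q))\otimes M^{\cusp}$ is noetherian.
\end{theorem}

The proof treats a generic part and a torsion part separately, a pattern familiar from twisted commutative algebras \cite{NSS}. The torsion part is controlled by smaller groups. For the generic part we show that substitutions can imitate multiplication by invariant functions. This uses the trace trick of Razmyslov and Zubrilin and an analog of Kemer polynomials (see \cite{KKR}), along with quadratic operators like those of Billig and Futorny \cite{BF}. The imitation fails for closed differential forms, the same exception that Rudakov \cite{Ru} found for modules over vector fields. We handle it by studying the de Rham cohomology of $\Hom(F,G)$ relative to a locus of reducible representations.

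\subsection{Outline}

We fix definitions in \S\ref{s:modules}. In \S\ref{s:generic} we describe generic values and torsion subquotients. Multiplication by invariants is the subject of \S\ref{s:mult}, and de Rham cohomology that of \S\ref{s:dR}. Theorem~\ref{thm:cusp} is proved in \S\ref{s:noeth} and Theorem~\ref{thm:main} in \S\ref{s:ident}. We work over $\bC$ until \S\ref{ss:final}.

\section{Modules and covariants} \label{s:modules}

\subsection{Modules}

The letter $F$ denotes a finitely generated free group, whose generators we call \defn{variables}. A \defn{module} is a functor $M$ from such groups to vector spaces, with commuting left and right actions of $F$ on $M(F)$ that are natural in $F$. If no actions are specified, they are trivial. Thus fully invariant ideals are the submodules of $F\mapsto\bC[F]$.

The image of $f\in M(F)$ under a homomorphism is an \defn{instance} of $f$. We regard $M(F)$ as a subspace of $M(F*F')$, and call the variables of $F'$ \defn{fresh} for $f$. If $\Phi$ and $M$ are finitely generated and $\Phi$ has trivial actions, then $\Phi\otimes M$ is finitely generated: write the generators in disjoint variables. Algebras and their ideals are also understood to be functors. If $f$ is killed by an element $z$ in fresh variables, then the ideal generated by $z$ kills the submodule generated by $f$.

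For a finite group $Q$, let $\Phi_Q(F)$ be the space of functions on $\Hom(F,Q)$. Let $\fv_Q(F)$ be the intersection of the kernels of all homomorphisms $F\to Q$. It has finite index, and homomorphisms that agree modulo $\fv_Q$ induce the same map on $\Phi_Q$.

\begin{lemma} \label{lem:length}
The module $\Phi_Q$ has finite length.
\end{lemma}

\begin{proof}
Nielsen moves permute the entries of a tuple and replace a repeated entry by~$1$. So $\Aut(F)$ has at most $2^{|Q|^2}$ orbits on $\Hom(F,Q)^2$. This bounds the length of the permutation representation $\Phi_Q(F)$ independently of $F$. A strict inclusion of submodules stays strict in all larger ranks.
\end{proof}

We call $M$ \defn{good} if $\Phi_Q\otimes M$ is noetherian for every $Q$. Subquotients and extensions of good modules are good.

\subsection{Covariants} \label{ss:cov}

Let $G$ be reductive, with Lie algebra $\fg$, and put $\gss=[\fg,\fg]$. The \defn{size} of $G$ is the pair $(\dim G,|\pi_0G|)$, ordered lexicographically. Put $Z(F)=\Hom(F,G)$.

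A \defn{datum} is a list $\rho,\rho',\sigma_1,\dots,\sigma_k$ of representations of $G$. Let $\cW(F)$ be the space of regular functions
\[
f(\varphi;u_1,\dots,u_k)\in\Hom(\rho',\rho),\qquad \varphi\in Z(F),\quad u_j\in Z^1(F,\sigma_j\varphi),
\]
that are multilinear in the cocycles $u_j$ and vanish if some $u_j$ is a coboundary. These are functions on $\Hom(F,\hat G)$, where $\hat G=(\bigoplus_j\sigma_j)\rtimes G$. The rule $afb=\rho\varphi(a)\,f\,\rho'\varphi(b)$ makes $\cW$ a module, and $G$ acts on it by conjugation.

Suppose $G$ is normal in a reductive group $N$, and the datum consists of representations of $N$. For a representation $U$ of $N$, we call $(U\otimes\cW)^N$ a \defn{covariant module} for $(G,N)$. It is a module over $B=\cO(Z)^N$. A $B$-module is \defn{torsion} if a non-zero ideal of $B$ kills it.

A submodule of $\cW$ is \defn{bounded} if it lies in finitely many isotypic components for $G$. Given any $N$, a bounded module embeds in a covariant module for $(G,N)$, compatibly with multiplication by $B$. Indeed, enlarge the members of the datum to representations of $N$. Since $G\cdot C_N(G)$ has finite index in $N$, only finitely many $N$-types occur, and $f\mapsto(n\mapsto nf)$ is the embedding. In particular, every covariant module for $G$ embeds in one for $(G,N)$.

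Let $G_\varphi$ be the Zariski closure of $\varphi(F)$, and call $\varphi$ \defn{dense} if $G_\varphi=G$. The components $Z_\psi$ of $Z(F)$ are indexed by $\psi\in\Hom(F,\pi_0G)$. If $Z_\psi$ has a dense point, then its very general point is dense. Every component can be extended to one with a dense point by adding variables.

\subsection{Results from invariant theory}

We use the following facts.
\begin{enumerate}
\item[(I1)] The orbit of $\varphi$ is closed if and only if $G_\varphi$ is reductive. In general, the closed orbit in its closure comes from a Levi factor of $G_\varphi$ \cite{Ri}. There are countably many conjugacy classes of reductive subgroups.
\item[(I2)] If $H\subset G$ is reductive, then $\cO(H^m)^H$ is finite over $\cO(G^m)^G$ \cite{Vi}.
\item[(I3)] Covariant modules satisfy the ascending chain condition on $B$-submodules. Indeed, finitely generated modules over the $\mathbf{FI}$-algebra $m\mapsto\cO(G)^{\otimes m}$ are noetherian \cite{Co,NR}, and one applies the Reynolds operator.
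\item[(I4)] The invariants of $\GL(V)$ on $\Hom(F,\GL(V))$ are spanned by products of at most $\dim V$ traces of words \cite{Pr}. We write $T_V$ for this algebra, or for its restriction to a subgroup. It is a finitely generated module.
\item[(I5)] Let $\fc_d\subset\bC[F_\infty]$ be the ideal spanned by the values of the Capelli polynomial with $d^2$ alternating variables. It kills representations of dimension $<d$, and maps onto the endomorphisms of an irreducible one of dimension $d$. For $c\in\fc_d$ and a polynomial $t$ in traces of words, there is $c^t\in\fc_d$ acting as $tc$ in every representation of dimension $d$ \cite{KKR}.
\end{enumerate}

\subsection{Cuspidal functions}

\begin{definition} \label{def:cusp}
A function $f\in\cW(F)$ is \defn{cuspidal} if the following holds for every closed subgroup $A\ne1$ of $G$ whose identity component is a torus (possibly trivial). If $\varphi(F)\subset N_G(A)$ and each $u_j$ takes values in $\sigma_j^A$, then the component of $f(\varphi;u_1,\dots,u_k)$ in $\Hom(\rho'^A,\rho^A)$ vanishes.
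\end{definition}

The cuspidal functions form an $N$-stable $\cO(Z)$-submodule. For a covariant module $M$, we write $M^{\cusp}$ for its cuspidal part. The embeddings of \S\ref{ss:cov} preserve cuspidality.

A datum is \defn{irreducible} if all its members are. It is \defn{faithful} if $G$ acts faithfully on the sum of $\gss$ and its members. If it is not faithful then $\cW^{\cusp}=0$, as one sees by taking $A$ to be the kernel.

For an irreducible representation $\beta$, let $I_\beta\subset\cO(Z)$ be generated by the determinants formed from $(\dim\beta)^2$ words in $\End(\beta)$. Its zeros are the $\varphi$ with $\beta\varphi$ reducible. Throughout, $\fs$ denotes a minimal non-zero $G$-stable ideal of $\gss$, and $G_\fs$ is the image of $G$ in $\Aut(\fs)$. By Jordan's theorem, irreducible representations of finite subgroups of $G_\fs$ have bounded dimension. Fix an irreducible representation $\beta_\fs$ of $G_\fs$ of larger dimension, and put $I(\fs)=I_\fs I_{\beta_\fs}$.

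\begin{lemma} \label{lem:burnside}
{\rm(a)} If $A$ is as in Definition~\ref{def:cusp} and acts non-trivially on $\fs$, then $I(\fs)$ vanishes on $\Hom(F,N_G(A))$.

{\rm(b)} Suppose the datum is irreducible and faithful. Let $I$ be the product of all the $I(\fs)$ and the $I_\beta$ for $\beta$ in the datum. Then $I\cW\subset\cW^{\cusp}$, and $I$ vanishes at no dense point.
\end{lemma}

\begin{proof}
A closed subgroup of $G_\fs$ that is irreducible on $\fs$ is finite or contains $G_\fs^\circ$. If it is also irreducible on $\beta_\fs$, it contains $G_\fs^\circ$. If $G_\fs^\circ$ normalizes the image of $A$, that image is finite and centralizes $G_\fs^\circ$, so it is trivial. This proves (a).

For (b), suppose $I$ does not vanish on $\Hom(F,N_G(A))$. By (a) and faithfulness, $A$ acts non-trivially on some member of the datum. That member is irreducible under $N_G(A)$, so it has no $A$-fixed vectors, and the condition for $A$ is empty.
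\end{proof}

\section{Generic values and torsion} \label{s:generic}

\subsection{Values at dense points}

Decomposing the datum and applying Young symmetrizers writes $\cW$ as a sum of modules $\cW_\lambda$. Here $\lambda$ consists of irreducible representations $\rho,\rho'$ and a partition $\lambda_\sigma$ for each irreducible $\sigma$. The value at $\varphi$ of an element of $\cW_\lambda$ lies in
\[
P_\lambda(\varphi)=\Hom(\rho',\rho)\otimes\bigotimes_\sigma \mathbf{S}_{\lambda_\sigma}(H_\sigma),\qquad H_\sigma=H^1(F,\sigma\varphi)^*.
\]
We call $(F,\psi)$ \defn{large} if $Z_\psi$ has a dense point and the rank of $F$ exceeds the number of rows of every partition under consideration. Then $P_\lambda(\varphi)\ne0$ on $Z_\psi$.

Let $\cN$ be a submodule of $\Phi_Q\otimes\bigoplus_\lambda U_\lambda\otimes\cW_\lambda$, where the $U_\lambda$ are finite dimensional vector spaces. Write $\cN(\varphi)$ for its space of values at $\varphi$. Let $C_\lambda(F,\psi)\subset\Phi_Q(F)\otimes U_\lambda$ be the smallest subspace containing the coefficients of the $\lambda$-components of the elements of $\cN(F)$, restricted to $Z_\psi$.

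\begin{proposition} \label{prop:values}
Let $(F,\psi)$ be large and let $\varphi\in Z_\psi$ be dense.
\begin{enumerate}
\item[(a)] $\cN(\varphi)=\bigoplus_\lambda C_\lambda(F,\psi)\otimes P_\lambda(\varphi)$.
\item[(b)] Any $e\colon F'\to F$ carries $C_\lambda(F',\psi e)$ into $C_\lambda(F,\psi)$.
\item[(c)] If $Q=1$ then $C_\lambda(F,\psi)$ is the same for all large $(F,\psi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose cocycles representing the classes in each relevant $H^1(F,\sigma\varphi)$. They define a homomorphism from $F$ to $\mathbf{G}=(\bigoplus_\sigma\sigma\otimes H_\sigma)\rtimes G$. Its image is Zariski dense. Otherwise some non-zero class would come from an algebraic cocycle on the reductive group $G$, and such cocycles are coboundaries.

A point of $\Hom(F',\mathbf{G})$ consists of $\varphi'\in Z(F')$ and linear maps $H^1(F,\sigma\varphi)\to Z^1(F',\sigma\varphi')$. Thus $f\in\cN(F')$ defines a regular function on $\Hom(F',\mathbf{G})$ with values in $\Phi_Q(F')\otimes\bigoplus U_\lambda\otimes P_\lambda(\varphi)$. Apply $\Phi_Q(e)$ to it. At the points $x\mapsto e(x)w_x$ with $w_x\in\fv_Q(F)$, its values are values of instances of $f$, so they lie in $\cN(\varphi)$. The closure of $\fv_Q(F)$ contains $\mathbf{G}^\circ$. Hence the values lie in $\cN(\varphi)$ for every $\varphi'\in Z_{\psi e}$ and all linear maps.

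Taking $e=1$ and $\varphi'=\varphi$, we see that $\cN(\varphi)$ is stable under $\prod\GL(H_\sigma)$. It is also stable under $G\times G$, by the two actions of $F$. The $P_\lambda(\varphi)$ are irreducible and pairwise non-isomorphic for the product of these groups. So $\cN(\varphi)=\bigoplus C'_\lambda\otimes P_\lambda(\varphi)$ for some $C'_\lambda\subset C_\lambda(F,\psi)$. A non-zero element of a Schur functor with $r$ rows stays non-zero under some linear map to any space of dimension $\ge r$. The previous paragraph therefore gives $e(C_\lambda(F',\psi e))\subset C'_\lambda$, which proves (a) and (b). If $Q=1$, the $w_x$ are arbitrary and every $\varphi'$ is allowed, which proves (c).
\end{proof}

\subsection{Extremal subgroups}

Let $\fa$ be a proper ideal of $B=\cO(Z)^N$. Let $\cG$ be the set of reductive subgroups $H\subset G$ such that $\fa$ vanishes on $\Hom(F,H)$ for all $F$. If $\fa$ vanishes at a point $\varphi$ with closed orbit, then $G_\varphi\in\cG$, since the tuples of words in $\varphi$ are dense in each power of $G_\varphi$.

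Call $G'\in\cG$ \defn{extremal} if it has maximal dimension and is maximal under inclusion. Such groups exist. Indeed, given an infinite ascending chain in $\cG$ of constant dimension, a Levi factor of the closure of its union lies in $\cG$ and has larger dimension.

Fix an extremal $G'$. Put $Z'=\Hom(-,G')$, $N'=N_N(G')$ and $B'=\cO(Z')^{N'}$. For a component $Z'_\psi$ with a dense point, let $\fp_\psi\subset B(F)$ be the prime of functions vanishing on it.

\begin{lemma} \label{lem:extremal}
\begin{enumerate}
\item[(a)] The prime $\fp_\psi$ is minimal over $\fa(F)$, and the localization $B'(F)_{\fp_\psi}$ is its residue field.
\item[(b)] Let $M'$ be a covariant module for $(G',N')$, and let $W_1\subset W_2$ be $B(F)$-submodules of $\Phi_Q(F)\otimes M'(F)$. They agree at $\fp_\psi$ if and only if they have the same values at a very general point of $Z'_\psi$.
\item[(c)] Let $W$ be a $B$-module killed by $\fa$, with each $W(F)$ finite over $B(F)$. Suppose $W(F)_{\fp_\psi}=0$ for all large $(F,\psi)$. Then every element of $W$ is killed by some $z\in B$, in fresh variables, that does not vanish on $Z'$.
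\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (I1) and (I2), $V(\fa(F))$ is a countable union of closed sets, namely the images of the components of $\Hom(F,H)$ for $H\in\cG$. So each irreducible component is one of these sets. If it contains the image of a dense point of $Z'_\psi$, then $G'$ is conjugate into $H$, hence to $H$, and the component is the image of $Z'_\psi$. An element of $N$ carrying one dense point of $Z'$ to another lies in $N'$. Thus the finite map of reduced schemes $\operatorname{Spec}B'(F)\to\operatorname{Spec}B(F)$ has a single point over a very general point of $V(\fp_\psi)$.

(b) Suppose the values agree. Then $\cO(Z')W_1$ and $\cO(Z')W_2$ agree on an $N'$-stable open set containing the closed orbit of a very general point. So some $t\in B'(F)$ is non-zero at that point and satisfies $tW_2\subset\cO(Z')W_1$. Apply the Reynolds operator and (a). The converse is clear.

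(c) Given $F$, choose $(F_1,\psi)$ large. If no $z\in B(F_1)\setminus\fp_\psi$ kills $W(F*F_1)$, then by (a) the support of $W(F*F_1)$ dominates $V(\fp_\psi)$. So over a very general $\varphi_1\in Z'_\psi$ there is a point of the support with closed orbit. Its group lies in $\cG$ and contains a conjugate of $G'$, so it is conjugate to $G'$. We may therefore take this point to be $(\varphi,\varphi_1)$ with $\varphi\in Z'(F)$. The support is stable under the automorphisms $x\mapsto xw$, for $x$ a variable of $F$ and $w\in F_1$. Hence it contains $Z'(F)\times\{\varphi_1\}$, and so $Z'(F)\times Z'_\psi$. This contradicts the hypothesis.
\end{proof}

\subsection{D\'evissage}

\begin{proposition} \label{prop:devissage}
Let $W$ be a torsion $B$-subquotient of a covariant module $M$. Then $W$ has a finite filtration whose graded pieces are $B$-subquotients of covariant modules $M'$ for proper reductive subgroups of $G$, with the same $\rho$ and $\rho'$. If $W$ is a subquotient of $M^{\cusp}$, the pieces are subquotients of the $M'^{\cusp}$.
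\end{proposition}

\begin{proof}
By (I3), it suffices to find one non-zero submodule of the required form in $W\ne0$. Passing to a submodule with maximal annihilator, we may assume that all non-zero $B$-submodules have the same annihilator $\fa\ne0$. Let $G'$ be extremal for $\fa$; it is a proper subgroup. By Lemma~\ref{lem:extremal}(c), no non-zero $B$-submodule of $W$ vanishes at $\fp_\psi$ for all large $(F,\psi)$.

Filter $M$ by the order of vanishing along $Z'$. The normal space at $\varphi$ is $Z^1(F,\fg/\fg')$. By equivariance, leading forms are invariant under translation by coboundaries. So polarizing leading forms embeds $\gr^jM$ in a covariant module $M'$ for $(G',N')$, whose datum is the old one with $j$ copies of $\fg/\fg'$ added. As leading forms are symmetric in these $j$ cocycles, the partitions that occur have at most $k+\dim\fg$ rows. One notion of ``large'' thus serves for all $j$.

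Leading forms of cuspidal functions are cuspidal. Indeed, let $A\subset G'$ and $\varphi(F)\subset N_{G'}(A)$. A normal vector with values in $(\fg/\fg')^A$ lifts to one with values in $\fg^A$, and the lift is tangent to $\Hom(F,N_G(A))$.

Write $W=W_2/W_1$ and give $W$ the induced filtration, so that $\gr^jW=\gr^jW_2/\gr^jW_1$. Fix a large $(F,\psi)$ and put $\fp=\fp_\psi$. Then $W(F)_\fp$ has finite length. We claim that $\Fil^jW(F)_\fp=0$ for $j\gg0$. Let $J$ be the ideal of the closure of $N\cdot Z'_\psi$. This closure is smooth along the closed orbit of a very general point of $Z'_\psi$. So, after localizing at $\fp$, an element of $\Fil^jM$ is an invariant section lying in $J^j$ times the module of all sections. Hilbert's finiteness theorem, applied to the Rees algebra of $J$, gives $\Fil^jM(F)_\fp\subset\fp^nM(F)_\fp$ for $j\gg n$. The claim follows from the Artin--Rees lemma.

Thus $\gr^jW(F)_\fp=0$ for all $j\ge j_0$. By Lemma~\ref{lem:extremal}(b) and Proposition~\ref{prop:values}(c), the same $j_0$ works for every large $(F,\psi)$. With the claim, this shows that $\Fil^{j_0}W$ vanishes at every large $\fp_\psi$, so it is zero. The last non-zero step of the filtration is the required submodule.
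\end{proof}

\subsection{Trace rings}

\begin{proposition} \label{prop:trace}
Let $G$ be a reductive subgroup of $L=\GL(V_1)\times\cdots\times\GL(V_r)$. Let $N=N_L(G)$, and let $T\subset B$ be generated by the $T_{V_i}$.
\begin{enumerate}
\item[(a)] $B$ is a finitely generated module, and $T$ contains a non-zero ideal $\fc$ of $B$.
\item[(b)] Every covariant module for $G$ satisfies the ascending chain condition on $T$-submodules.
\end{enumerate}
In particular, $B$-submodules of covariant modules are finitely generated.
\end{proposition}

\begin{proof}
We use induction on the size of $G$. By Proposition~\ref{prop:devissage}, torsion $B$-subquotients of covariant modules then satisfy the chain condition in (b).

Apply Lemma~\ref{lem:extremal} to the pair $(L,L)$ and the ideal of invariants vanishing on $Z$, for which $G$ is extremal. Parts (a) and (c), with $W=B/T$, show that for each $b\in B$ there is a non-zero $z\in T$ in fresh variables with $zb\in T$.

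By Weyl's polarization theorem, $B$ is generated as an algebra by the instances of finitely many elements. Choose one $z$ for all of them, and let $\fa\subset T$ be the ideal it generates. Then each $B(F)/T(F)$ is killed by a power of $\fa(F)$. Since $B/\fa B$ is torsion, we have $B=W+\fa B$ for a finitely generated $T$-submodule $W\supset T$. Hence $B=W$, and $B$ is finitely generated by (I4). Choosing $z$ for module generators of $B$ now gives $\fc$.

Let $W$ be a $T$-submodule of a covariant module, which we may take to be one for $(G,N)$. Then $\fc W\subset W$ is a $B$-submodule, so it is finitely generated by (I3) and (a). As $BW/\fc W$ is torsion, $W/\fc W$ is finitely generated too.
\end{proof}

\section{Multiplication by invariants} \label{s:mult}

\subsection{Statement} \label{ss:statement}

Fix an irreducible faithful datum, and a finite group $Q$ having $\pi_0G$ as a direct factor. Put $S=[G^\circ,G^\circ]$ and $\Sigma=\bigoplus_j\sigma_j$. Let $\Xi$ be the span of $\Ad(S)$ in $\End(\gss)$, that is, the sum of the endomorphism algebras of the simple ideals. The group $G$ acts on $\Xi$ by conjugation, with the same kernel as on $\gss$. So $G$ embeds in
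\[
L=\GL(\Xi)\times\GL(\rho)\times\GL(\rho')\times\GL(\Sigma).
\]
Define $N$, $B$ and $T$ as in Proposition~\ref{prop:trace}.

Let $\cW_\lambda$ be a summand of $\cW$. We call $\fs$ \defn{resonant} for $\lambda$ if it acts trivially on $\rho$, on $\rho'$ and on every $\sigma_j\not\cong\fs$, and if $\lambda_\fs$ is a single column, possibly empty. Let $S_\fs$ be the connected subgroup with Lie algebra $\fs$. Cocycles with values in $\fs$ are tangent vectors to the fibers of $Z(F)\to\Hom(F,G/S_\fs)$. So for resonant $\fs$, elements of $\cW_\lambda$ are differential forms along these fibers, with coefficients pulled back from the base.

The exterior derivative $d_\fs$ along the fibers is a map of modules. (Its values need not vanish on coboundaries.) Let $D_\lambda$ be the product of the commuting operators $d_\fs$ over all resonant $\fs$. It is the identity if there are none.

An \defn{admissible operator} is a linear combination of maps $f\mapsto a\,e(f)\,b$, where $e\colon F\to F*F'$ satisfies $e(x)\in x\,\fv_Q(F*F')$ for each variable $x$ of $F$. We call the variables of $F'$ \defn{auxiliary}. Substituting arbitrary words for them preserves admissibility.

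\begin{proposition} \label{prop:key}
Let $f=(f_1,\dots,f_a)$ be a tuple in $\cW(F)$, with $f_1\in\cW_\lambda(F)$ and $D_\lambda f_1\ne0$. Let $\cA$ be the space of tuples $\alpha f$ with $\alpha$ admissible. Then there is $g\in\cA$ with $g_1\ne0$ and $Bg\subset\cA$.
\end{proposition}

We say that $g\in\cA$ \defn{absorbs} an algebra $T_1$ if $tg\in\cA$ for all $t\in T_1$ in fresh variables, and hence for all $t\in T_1$. Further admissible operations preserve this property.

For a variable $x$ and a linear combination $\kappa$ of words in other variables, let $R_x(\kappa)$ be the corresponding combination of the substitutions $x\mapsto xw$. It acts through the right regular representation of $\hat G$ in the variable $x$. Write $\iota^j_{x,v}$ for the infinitesimal right translation in $x$ by $v\in\sigma_j$.

\subsection{Substitutions with constants}

Let $\cF$ be the span of the functions obtained from the $\alpha f_1$ by setting some auxiliary variables equal to constants in $G\subset\hat G$.

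\begin{lemma} \label{lem:constants}
There is a non-zero $g\in\cF$ such that $hg\in\cF$ for every $\fs$ and every regular function $h$ on a power of $G_\fs$, evaluated on fresh variables.
\end{lemma}

\begin{proof}
Say that $g$ \defn{absorbs} $\fs$ if this holds for the given $\fs$. The operations below preserve this property, so we can treat the ideals $\fs$ one at a time.

Elements of $G^\circ$ are values of words in $\fv_Q$. Hence $\cF$ is stable under $x\mapsto xw\exp(ta)w^{-1}$, for $a\in\gss$ and $w$ a word in constants and fresh variables $y$. Differentiating, we see that $\cF$ is stable under right translation in any one variable by the Lie algebra $\mathfrak{L}$ generated by the maps $y\mapsto\Ad(w)a\in\operatorname{Lie}\hat G$. This Lie algebra is stable under $\Ad(G)$ and $\Ad(y)$.

Note that if $\fs$ acts non-trivially on a representation $\beta$, then $G\to G_\fs$ factors through $\beta(G)$. There are three cases.

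\emph{Case 1: $\fs$ acts non-trivially on $\rho$ or $\rho'$}, say on $\rho$. The constants span $\End(\rho)$. So left multiplications produce multiplication by any matrix coefficient of $\rho(y^{\pm1})$, and every $g$ absorbs $\fs$.

\emph{Case 2: $\fs$ acts non-trivially on some $\sigma=\sigma_j\not\cong\fs$.} Then $\sigma$ does not occur in $\fg$. Take the $\sigma$-isotypic part of $\Ad(y_1)a$ for $a\in\fs$, and apply $\Ad(G)$ and $\Ad(y)$. This gives the operators
\[
h(y)\sum_{\sigma_j\cong\sigma}\ell(\varphi(y_1),u_j(y_1))\,\iota^j_{x,v}.
\]
Here $h$ is any function on a power of $\sigma(G)$, and $\ell\neq0$ is a fixed function, linear in its second argument. The summands evaluate different cocycles on $y_1$, so they cannot cancel. Given $g\ne0$, suitable $x$ and $v$ therefore yield a non-zero element absorbing $\fs$.

\emph{Case 3: otherwise.} Let $u_1,\dots,u_p$ be the cocycles with values in $\fs$. The elements of $\mathfrak{L}$ generated from $a\in\fs$ act as Lie derivatives along the fibers. Their components in $\fg$ form a $G$-stable Lie subalgebra of $\fs\otimes\cO$. This has the form $\fs\otimes C$ for an algebra $C$, and $C$ contains the matrix coefficients of $\Ad(y^{\pm1})$. Substituting existing variables for fresh ones, we conclude that $\cF$ is stable under the Lie derivative $L_X$ along every vertical vector field $X$ with coefficients pulled back from a power of $G_\fs$.

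Let $X,X'$ be such fields in the variables of $g$, and let $c,c'$ be functions of fresh variables. Then
\[
L_{cX}=cL_X+E_X(dc),\qquad E_X(dc)=\sum_{j\le p}dc(u_j)\,\iota^j_X,
\]
where $\iota^j_X$ is contraction in the $j$th slot. Put $P(c,c')=L_{cX}L_{c'X'}$. Expanding gives
\begin{align}
P(hb^2,1)-2P(hb,b)+P(h,b^2)&=-2h\,E_X(db)E_{X'}(db), \label{eq:second}\\
P(h,b)-P(hb,1)&=h\big(L_XE_{X'}(db)-E_X(db)L_{X'}\big) \label{eq:first}\\
&\qquad+E_X(dh)E_{X'}(db). \notag
\end{align}

Suppose $\fs$ is not resonant and $g\ne0$. All our operations commute with permutations of $u_1,\dots,u_p$, so $g$ is not alternating in them. Then $E_X(db)E_{X'}(db)g\ne0$ for some $X,X',b$. By \eqref{eq:second}, this element absorbs $\fs$.

Suppose $\fs$ is resonant and $d_\fs g\ne0$. If $p=0$, take $L_Xg$. Otherwise apply $p$ operators \eqref{eq:first}, with disjoint sets of fresh variables, and with all the fields $X_i,X_i'$ in the variables of $g$. Each term of each operator evaluates at least one of the $p$ cocycles on its own fresh variables. The terms involving $dh$ use two cocycles, and so they drop out. The result is thus $h_1\cdots h_p$ times an element that is independent of the $h_i$ and absorbs $\fs$. For non-constant $b_i$, this element is non-zero provided that
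\[
\prod_{i=1}^p\big(L_{X_i}\iota^i_{X_i'}-\iota^i_{X_i}L_{X_i'}\big)g\ne0.
\]
If this product vanished for all choices, it would vanish for all local analytic fields on a fiber, since it depends only on jets. Take coordinate fields $X_i=\partial_0$ and $X_i'=\partial_i$. We get $\partial_0^{\,p-1}(d_\fs g)_{01\cdots p}=0$ in every coordinate system. Reparametrizing the $0$th coordinate forces $d_\fs g=0$, a contradiction.

To finish, start with $f_1$ and treat the resonant ideals first. The operators for $\fs$ commute with $d_{\fs'}$ for the other resonant $\fs'$. So we can choose them to keep the product of the remaining $d_{\fs'}$ non-zero on our element. Then treat the non-resonant ideals.
\end{proof}

\subsection{The semisimple part}

For an irreducible representation $\beta$ of $S$, the ideal $\Id(\beta)$ is prime. We need the following observation (compare \cite[Theorem~6.1]{Ku}).

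\begin{lemma} \label{lem:sameid}
Let $\beta,\tau$ be irreducible representations of $S$, with $\tau$ faithful on $\gss$. If $\Id(\beta)\subset\Id(\tau)$, then these ideals are equal and $\beta(S)$ is conjugate to $\tau(S)$. In particular, the Casimir element of the Killing form has the same eigenvalue on $\beta$ and $\tau$.
\end{lemma}

\begin{proof}
In rank $m\ge2$, the algebra $\bC[F]/\Id(\beta)$ is a prime affine PI-algebra. Its Gelfand--Kirillov dimension is the transcendence degree $(m-1)\dim\beta(S)$ of its trace ring. Proper quotients have smaller dimension, so the ideals are equal. The two algebras then have the same reduced traces. By (I2), a dense point for $\tau(S)$ is conjugate to a point of $\Hom(F,\beta(S))$. Both groups are connected of the same dimension.
\end{proof}

\begin{lemma} \label{lem:Xi}
Some $g\in\cA$ with $g_1\ne0$ absorbs $T_\Xi$.
\end{lemma}

\begin{proof}
We may assume $S\ne1$. Let $\sigma_1,\dots,\sigma_l$ be the $\sigma_j$ on which $S$ acts non-trivially.

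Take $g$ from Lemma~\ref{lem:constants}. Some product $\prod_{j\le l}\iota^j_{x_j',v_j}$ is non-zero on $g$. Since $\gss\sigma_j=\sigma_j$, we may assume $v_j=a_jv_j'$ with $a_j\in\gss$. Substitute $x_j'\mapsto x_j'x_j^n$, where the $x_j$ are distinct fresh variables and $n$ is the exponent of $Q$. Now $\prod\iota^j_{x_j,v_j}g$ is non-zero at a point where all $\varphi(x_j)=1$. We may still multiply $g$ by functions of the $\Ad\varphi(x_j)$.

Let $\Delta_j$ be the Casimir operator of $\gss$ acting on $x_j$ by right translation. The commutator $[\Delta_j,\iota^j_{x_j,v_j'}]$ has order one along $S$, and its symbol at the covector dual to $a_j$ is $\pm2\iota^j_{x_j,v_j}$. Choose a function $h_j$ of $\Ad\varphi(x_j)$ that vanishes at $1$ and has this covector as its differential. We can take $h_j$ to be $S$-isotypic, of a highest weight far from all walls. Also choose a non-zero $h_0$ of this type in a fresh variable $x_0$. Then $\prod_j[\Delta_j,\iota^j_{x_j,v_j'}]$ is non-zero on $h_0\cdots h_lg$.

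Let $\pi^x_\tau$ denote isotypic projection for right translation by $S$ in $x$. We have found irreducible representations $\tau_0,\tau_j,\tau_j'$ of $S$, all faithful on $\gss$, such that $\tau_j$ and $\tau_j'$ have different Casimir eigenvalues and the operator
\begin{equation} \label{eq:test}
\pi^{x_0}_{\tau_0}\prod_{j=1}^l\pi^{x_j}_{\tau_j'}\,\iota^j_{x_j,v_j'}\,\pi^{x_j}_{\tau_j}
\end{equation}
is non-zero on $\cF$. This operator commutes with specializing other variables to constants. So it is non-zero on $g_1$ for some $g\in\cA$.

Let $\cR$ be a finite dimensional representation of $\hat G$ containing those generated by the $g_i$ under right translation in each $x_j$. For $\tau$ faithful on $\gss$, let $J_\tau$ be the intersection of the ideals $\Id(\beta)\ne\Id(\tau)$, where $\beta$ runs over the constituents of $\cR|_S$. By Lemma~\ref{lem:sameid}, $J_\tau\not\subset\Id(\tau)$.

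Take $l+1$ disjoint infinite sets of fresh variables. Let $H_j$ be the second derived subgroup of $\fv_Q$ on the $j$th set. Its words take values in $(\bigoplus_{i\le l}\sigma_i)\rtimes S$. Evaluating $J_\tau$ on $H_j$ gives an ideal of $\bC[H_j]$. For $j\ge1$, let $\kappa_j$ lie in the product of the ideals obtained from $J_{\tau_j'}$ and $J_{\tau_j}$. Then $\kappa_j$ kills $\cR$ whenever $u_1,\dots,u_l$ vanish on the $j$th set. So in each term of
\[
g'=\prod_{j=1}^lR_{x_j}(\kappa_j)\,g,
\]
all of $u_1,\dots,u_l$ are evaluated on the sets numbered $1,\dots,l$. Consequently $\bC[H_0]$ acts on $g'$, in the variable $x_0$, through $S$.

Apply Proposition~\ref{prop:trace}(a) to $\tau_0(S)\subset\GL(\tau_0)$. It gives a non-zero trace polynomial $z$ such that $zt$ is a trace polynomial whenever $t$ is a polynomial in the functions $\tr\Ad(w)$. Take $\kappa\in J_{\tau_0}$ and $c\in\fc_{\dim\tau_0}$, and evaluate $\kappa_0=\kappa c^z$ on $H_0$. By Lemma~\ref{lem:sameid}, $\kappa c^{zt}$ acts as $t\kappa_0$ on every constituent of $\cR|_S$. Hence $g''=R_{x_0}(\kappa_0)g'$ absorbs the algebra $T_H$ generated by the $\tr\Ad(w)$, for $w$ in the second derived subgroup of $\fv_Q$.

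We can arrange $g''_1\ne0$. Choose values of the fresh variables for which $H_0$ is dense in $S$ and $H_j$ is dense in $\sigma_j\rtimes S$. At these values, the image of $\bC[H_j]$ in $\End(\cR)$ contains the $\pi_\tau$ and, for $j\ge1$, the $\iota^j_v$. An ideal of this image that acts non-trivially on $\tau$ contains the idempotent $\pi_\tau$. So the possible $\kappa_j$ span a space of operators containing \eqref{eq:test}.

Finally, choose words $h_1,\dots,h_d$ in the second derived subgroup of $\fv_Q$ that generically form a basis of $\Xi$. Let $\delta=\det(\tr\Ad(h_ih_j))\neq0$. The matrix of $x$ on $\Xi$ is computed from the $\tr\Ad(xh_ix^{-1}h_j)$, so $\delta\tr_\Xi(x)\in T_H$. By (I4), $\delta^dg''$ absorbs $T_\Xi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

Take $g$ from Lemma~\ref{lem:Xi}. Multiply it on the left and right by suitable elements of $\fc_{\dim\rho}$ and $\fc_{\dim\rho'}$ in fresh variables. By (I5), we may then assume that $g$ absorbs $T_\rho$ and $T_{\rho'}$ as well.

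We now perform one construction twice. Each time, $g$ absorbs an algebra $T_1$, and we arrange that it also absorbs the trace ring of $\bigoplus_{j\in J}\sigma_j$.
\begin{itemize}
\item The first time, $T_1$ is generated by $T_\Xi$, $T_\rho$ and $T_{\rho'}$. We take $\fv=[\fv_Q,\fv_Q]$, and $J$ consists of the $j$ such that $G^\circ$ acts non-trivially on $\sigma_j$.
\item The second time, $T_1$ also contains the trace ring just obtained. We take $\fv=\fv_Q$ and $J=\{1,\dots,k\}$.
\end{itemize}
Words in $\fv$ take values in $S$, respectively $G^\circ$. On this group, the representation defining $T_1$ has finite kernel. So the eigenvalues of a word in $\fv$, in any representation, are integral over $T_1$.

Let $F_0$ be free on many fresh variables. At the generic point of every component of $\Hom(F_0,\hat G)$, the closure of $\fv(F_0)$ is then connected, with unipotent radical $\bigoplus_{j\in J}\sigma_j$. Choose a finitely generated subgroup $\Gamma\subset\fv(F_0)$ with the same closures.

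Let $\cR$ be a faithful representation of $\hat G$ containing the right translates of the $g_i$ in each variable. Let $\mathbf{K}$ be the localization of $T_1(F_0)$ at a minimal prime, and put $A=\cO(\Hom(F_0,\hat G))\otimes_{T_1}\mathbf{K}$. Each element of $\Gamma$ is algebraic over $\mathbf{K}$ in $\End(\cR)\otimes A$. By Shirshov's theorem, $\Gamma$ generates a finite dimensional $\mathbf{K}$-algebra.

Take the Zariski closure of $\Gamma$ in the unit group of this algebra, and let $\mathfrak{u}$ be the Lie algebra of its unipotent radical. At each generic point of $A$, the span of $\mathfrak{u}$ is $\bigoplus_{j\in J}\sigma_j$. Since $A$ is reduced, $\mathfrak{u}\subset\bigoplus_{j\in J}\sigma_j\otimes A$. Clearing denominators, we obtain for each $j\in J$ an element $\kappa_j\in T_1(F_0)[\Gamma]$ that acts on $\cR$ as $\sum_{i\in J}\iota^i_{h_i}$. Here $h_i$ is a $\sigma_i$-valued function, linear in $u_i$, and $h_j\ne0$.

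For $c_j=\sum_wc_{j,w}w\in\fc_{\dim\sigma_j}$, put $\kappa_j'=\sum_wc_{j,w}\,w\kappa_jw^{-1}$. It acts as $\sum_i\iota^i_{c_jh_i}$. Use disjoint fresh variables for all the $\kappa_j$ and $c_j$, choose variables $x_j$ of $g$, and put
\[
g'=\prod_{j\in J}R_{x_j}(\kappa_j')\,g.
\]
Since $g$ absorbs $T_1$, the tuple $g'$ lies in $\cA$ and absorbs $T_1$.

Expanding gives one term for each permutation $s$ of $J$, in which the $j$th operator uses the cocycle $u_{s(j)}$. Different terms cannot cancel. For suitable $x_j$ and $c_j$, the term $s=1$ of $g_1'$ is non-zero. By (I5), a non-zero term has $\dim\sigma_{s(j)}\ge\dim\sigma_j$ for all $j$, and so equality holds. Therefore replacing $c_j$ by $c_j^{\tr(w)}$, and summing over $j$, multiplies $g'$ by $\sum_{j\in J}\tr\sigma_j\varphi(w)$. This can be iterated, which completes the construction.

After the second round, $g$ absorbs $T$. Multiply it by a non-zero element, in fresh variables, of the ideal $\fc$ from Proposition~\ref{prop:trace}. The result absorbs $B$. \qed

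\section{De Rham cohomology} \label{s:dR}

\subsection{Statement}

For a finite group $Q$ with representations $\sigma_1,\dots,\sigma_q$, consider the module of all functions of $\varphi\in\Hom(F,Q)$ and $u_j\in Z^1(F,\sigma_j\varphi)$ that are multilinear in the $u_j$. A module has \defn{finite type} if it has a finite filtration by subquotients of such modules.

In this section we assume $\fg=\fs$ and $G=G_\fs$. Put $I=I(\fs)$, and let $V(F)\subset Z(F)$ be its zero locus. Let $\Omega$ be the algebraic de Rham complex of $Z$. For $\mu\ge1$, put
\[
K_\mu=\{\omega\in I^\mu\Omega : d\omega\in I^\mu\Omega\}.
\]
This is a subcomplex consisting of $\cO(Z)$-submodules, and it contains $I^{\mu+1}\Omega$.

\begin{proposition} \label{prop:dR}
Each $H^p(K_1)$ has finite type.
\end{proposition}

\subsection{Comparison with topology}

\begin{lemma} \label{lem:euler}
Let $J\subset\cO(Z(F))$ be the ideal of a closed orbit. There is a $G$-invariant vector field that preserves $I$, vanishes on the orbit, and acts as the identity on $J/J^2$.
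\end{lemma}

\begin{proof}
Let $\varphi$ lie in the orbit, and let $(\hat\cO,\mathfrak{m})$ be its completed local ring. Let $H_n$ be the Zariski closure of the tautological image of $F$ in the algebraic group $G(\hat\cO/\mathfrak{m}^n)$. The maps $H_{n+1}\to H_n$ are surjective.

For each irreducible constituent $\theta$ of $\fs$ under the reductive group $G_\varphi$, choose a projector of $Z^1(F,\theta)$ whose kernel is the space of coboundaries. These combine to a projector $p$ of the tangent space $Z^1(F,\fs)$. By the density argument in Proposition~\ref{prop:values}, $\operatorname{Lie}H_2$ contains the linear function $u\mapsto(pu)(x)$ for each variable $x$. Lift it to $v_x\in\varprojlim\operatorname{Lie}H_n\subset\fs\otimes\hat\cO$.

In any representation $\beta$, the operator $v_x$ lies in the $\hat\cO$-span of the words. So the formal vector field $(v_x)_x$ preserves that span, and hence preserves $I_\beta$. Let $\mathcal{T}$ be the module of regular fields preserving $I$. By flatness of completion, some $v\in\mathcal{T}$ vanishes at $\varphi$ and has linear part $p$.

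Let $\mathcal{T}_0\subset\mathcal{T}$ consist of the fields vanishing on the orbit. By equivariance, $\mathcal{T}/\mathcal{T}_0$ is a subbundle of the tangent bundle of $Z(F)$ restricted to the orbit. So near $\varphi$ we have $v=v_0+\sum t_iX_i$, where $v_0\in\mathcal{T}_0$, the $X_i\in\mathcal{T}$ are independent at $\varphi$, and $t_i(\varphi)=0$. As $p$ kills the tangent space of the orbit, so does each $dt_i$. Replacing $t_i$ by an element of $J$ with the same differential, we may assume $v\in\mathcal{T}_0$.

The image of $\mathcal{T}_0$ in $\End(J/J^2)$ is an equivariant subbundle that contains the identity at $\varphi$. So it contains the identity section. Lift this section and average.
\end{proof}

\begin{lemma} \label{lem:dmod}
Let $C$ be a bounded complex of finite modules over an affine $\bC$-algebra, whose differentials are differential operators. If its completion at every closed point is acyclic, then $C$ is acyclic.
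\end{lemma}

\begin{proof}
We may assume that the algebra is a polynomial ring $A$, with Weyl algebra $\mathcal{D}$. Then $P=C\otimes_A\mathcal{D}$ is a perfect complex of right $\mathcal{D}$-modules, with $P\otimes^L_{\mathcal{D}}A=C$ and $P\otimes^L_{\mathcal{D}}\hat A_x=\hat C_x$. The latter is the linear dual of the derived fiber at $x$ of $\mathrm{RHom}_{\mathcal{D}}(P,\mathcal{D})$. By Kashiwara's equivalence and generic freeness, a non-zero bounded complex of coherent $\mathcal{D}$-modules has a non-zero derived fiber. So $P$ is acyclic, and hence so is $C$.
\end{proof}

\begin{lemma} \label{lem:compare}
There is a natural isomorphism $H^*(\Omega/K_1)\cong H^*(V,\bC)$.
\end{lemma}

\begin{proof}
Fix $F$ and a representation $U$ of $G$. We apply Lemma~\ref{lem:dmod} to $(U\otimes K_\mu/K_{\mu+1})^G$, over $\cO(Z(F))^G$. A closed point corresponds to a closed orbit. If the orbit is not in $V$, the completion is zero.

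Otherwise, take $J$ and a vector field $v$ as in Lemma~\ref{lem:euler}, and filter $\Omega$ by the powers of the ideal generated by $J$ and $dJ$. The Lie derivative $L_v$ acts on the $n$th graded piece by $n$, and $K_\mu$ lies in the first step. Both $L_v$ and $\iota_v$ preserve $K_\mu$. By the Artin--Rees lemma and Hilbert's finiteness theorem, this filtration induces the adic topology on $(U\otimes K_\mu)^G$. So $L_v=d\iota_v+\iota_vd$ is invertible on the completion, which is therefore acyclic.

Hence every $K_\mu/K_{\mu+1}$ is acyclic, and $\Omega/K_1$ is quasi-isomorphic to $\varprojlim\Omega/I^\mu\Omega$. By Hartshorne's theorem \cite[Ch.~IV]{Ha}, the latter computes $H^*(V,\bC)$.
\end{proof}

\subsection{Compact groups}

Let $G_c$ be a maximal compact subgroup of $G$, with associated adjoint $g\mapsto g^*$. Put $V_c=V\cap\Hom(-,G_c)$. The next argument adapts the polar retraction of Florentino and Lawton \cite{FL}.

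\begin{lemma} \label{lem:compact}
The restriction $H^*(V,\bC)\to H^*(V_c,\bC)$ is injective.
\end{lemma}

\begin{proof}
Write $\varphi=(g_1,\dots,g_m)$. Its energy $\sum\|\log g_i^*g_i\|^2$ is a proper function on $G^m$. Along an orbit, it is given by a geodesically convex function on $G/G_c$. So the points of $V$ that minimize the energy in their orbit form the closed set
\[
\mathcal{M}=\Big\{\varphi\in V:\ \sum\log g_i^*g_i=\sum\log g_ig_i^*\Big\}.
\]
Let $\varphi\in\mathcal{M}$, and let $P$ be the orthogonal projector onto a $\varphi$-stable subspace of any representation. Let $\delta_i$ be the determinant of $g_i$ on that subspace. Concavity of the logarithm gives
\[
\tr(P\log g_i^*g_i)\le\log|\delta_i|^2\le\tr(P\log g_ig_i^*),
\]
with equality on the left only if $P$ commutes with $g_i^*g_i$. Summing over $i$ shows that equality holds. So the subspace is stable under the $g_i^*$. Thus $\varphi$ has a closed orbit, and the homotopy $g_i(g_i^*g_i)^{-t/2}$ moves $\mathcal{M}$ into $V_c$ inside $V$.

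It remains to see that $H^*(V)\to H^*(\mathcal{M})$ is an isomorphism. By \cite{Ne,Sc}, $V$ deformation retracts over $V/\!/G$ onto the Kempf--Ness set. That set is proper over $V/\!/G$, with fibers homotopy equivalent to the closed orbits. The map $\mathcal{M}\to V/\!/G$ is also proper, because compact sets lift to bounded sets and a point of $\mathcal{M}$ minimizes the energy in its fiber. In a closed orbit, the minimizers in $G/G_c$ attached to each point form a non-empty convex set. So each fiber of $\mathcal{M}$ is homotopy equivalent to the closed orbit containing it. Now compare the Leray spectral sequences.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dR}]
Let $H$ be a compact Lie group. The rational cohomology of a component of $\Hom(F,H)$ is an exterior algebra on the duals of its homotopy groups. These homotopy groups are naturally $Z^1(F,\pi_nH^\circ)$, with $F$ acting through $\pi_0H$. Filtering by powers of the augmentation ideal shows that $H^q(\Hom(-,H),\bC)$ has finite type. This applies in particular to $H^q(\Omega)=H^q(\Hom(-,G_c),\bC)$.

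Let $X$ be the union of the Grassmannians of non-zero proper subspaces of $\fs$ and of $\beta_\fs$. Put
\[
Y_a(F)=\{(\xi,\varphi)\in X^{a+1}\times\Hom(F,G_c):\varphi(F)\text{ fixes }\xi\}.
\]
This is the \v{C}ech nerve of the proper surjection $Y_0\to V_c$. So there is a natural spectral sequence from the $H^b(Y_a)$ to $H^{a+b}(V_c)$.

Triangulate $X^{a+1}$ so that the $G_c$-orbit type is constant on each open simplex. Over an open simplex, $Y_a(F)$ is naturally the product of the simplex with $\Hom(F,H)$, where $H$ is a stabilizer. Filtering by skeleta shows that $H^b(Y_a)$ has finite type. Hence so does $H^q(V_c)$. By Lemmas~\ref{lem:compare} and~\ref{lem:compact}, so does $H^q(\Omega/K_1)$. The long exact sequence finishes the proof.
\end{proof}

\section{The noetherianity theorem} \label{s:noeth}

\subsection{The induction} \label{ss:induction}

We prove Theorem~\ref{thm:cusp} by induction on the size of $G$, and then on the number $k$ of cocycles. By \S\ref{ss:cov}, the theorem is equivalent to the statement that bounded cuspidal modules are good. We may assume that the datum is irreducible and faithful, and we use the notation of \S\ref{ss:statement}. Proposition~\ref{prop:devissage} and the inductive hypothesis give:
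\begin{itemize}
\item[($\ast$)] Torsion $B$-subquotients of bounded cuspidal modules for $G$ are good.
\end{itemize}

We will meet functions that need not vanish on coboundaries. Restricting a cocycle $u_j$ to coboundaries is a map of modules. Its target consists of functions with one cocycle fewer and an extra constant factor $\sigma_j^*$. Repeating this filters such a module by submodules of sums of modules $\cW$. We call this the \defn{coboundary filtration}.

\begin{lemma} \label{lem:fintype}
Let $X$ have finite type, and let $Y$ be a bounded cuspidal module for a group $G''$ with $\dim G''<\dim G$. Then $X\otimes Y$ is good.
\end{lemma}

\begin{proof}
Filter $X$ by the image of $\varphi$, and then by coboundaries. We may thus assume that $X\subset\cW$ for a finite group $Q'$ and irreducible $\sigma_j$, and that its elements vanish when $\varphi$ is not surjective. Let $\bar Q$ be the image of $Q'$ in $\prod\GL(\sigma_j)$, and let $\bar X$ be the full module of this kind for $\bar Q$. Then $X$ is a subquotient of $\Phi_{Q'}\otimes\bar X$.

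The module $\bar X$ is cuspidal: a non-trivial subgroup of $\bar Q$ either has a proper normalizer, or is normal and has no fixed vectors in some $\sigma_j$. Hence $\bar X\otimes Y$ is cuspidal for $\bar Q\times G''$, because a non-trivial subgroup projects non-trivially to one factor. This group has smaller dimension than $G$.
\end{proof}

\subsection{Closed forms}

\begin{proposition} \label{prop:closed}
Let $X\subset\cW_\lambda^{\cusp}$ be a bounded $B$-submodule. Then $X\cap\ker D_\lambda$ is good.
\end{proposition}

\begin{proof}
Let $\fs_1,\dots,\fs_r$ be the resonant ideals, and let $p_i$ be the length of the column $\lambda_{\fs_i}$. Put $G_i=G_{\fs_i}$. Let $G_0$ be the image of $G$ acting on the remaining ideals and the remaining members of the datum. These members form an irreducible faithful datum for $G_0$. The group $G$ has finite index in $G_0\times\cdots\times G_r$, so $Z(F)$ is open and closed in the product of the $\Hom(F,G_i)$.

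Let $K(i)$ be the complex $K_1$ for $G_i$, and let $I_0$ be the ideal of Lemma~\ref{lem:burnside}(b) for $G_0$. The ideal $I_0\prod_iI(\fs_i)^2$ of $\cO(Z)$ is $G$-stable and vanishes at no dense point. Invariants separate the closed orbit of a dense point from the finitely many $N$-translates of its zero locus. So it contains a non-zero ideal $\fa$ of $B$. By ($\ast$), it suffices to treat $\fa X\cap\ker D_\lambda$.

Extension by zero sends each element of $\fa X$ into
\[
Y=K(1)^{p_1}\otimes\cdots\otimes K(r)^{p_r}\otimes\cW(G_0)^{\cusp}.
\]
Here, and below, each factor is cut down to a fixed finite set of isotypic components. Extension by zero commutes with $D_\lambda$. So $\fa X\cap\ker D_\lambda$ is contained in $\res(Y\cap\ker D_\lambda)$, where $\res$ is the map of modules given by restriction to $Z$.

We have $Y\cap\ker D_\lambda=\sum_iY_i$, where $Y_i$ is obtained by replacing the $i$th factor with its closed forms. There is an exact sequence
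\[
Y_i'\xrightarrow{\ d\ }Y_i\longrightarrow X_i\otimes Y_i''\longrightarrow0.
\]
Here $Y_i'$ has $K(i)^{p_i-1}$ as its $i$th factor, $Y_i''$ omits that factor, and $X_i\subset H^{p_i}(K(i))$.

The pieces of the coboundary filtrations of $\res(Y_i')$ and $Y_i''$ are cuspidal, for $G$ and for $\prod_{j\ne i}G_j$ respectively. Indeed, if $A$ acts non-trivially on one of the $\fs_j$ that is present, then Lemma~\ref{lem:burnside}(a) applies. Otherwise $A$ embeds in $G_0$.

Now $\res(Y_i')$ involves only $k-1$ cocycles, so it is good by induction. Hence so is $\res(dY_i')=d\res(Y_i')$. The module $X_i\otimes Y_i''$ is good by Proposition~\ref{prop:dR} and Lemma~\ref{lem:fintype}. Thus each $\res(Y_i)$ is good.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cusp}}

Consider functions of $k$ cocycles with values in $\Sigma$. Let $\cW^+$ be the summand supported on those $k$-tuples of irreducible summands that are isomorphic to a permutation of $(\sigma_1,\dots,\sigma_k)$. It is $N$-stable and contains $\cW$. By \S\ref{ss:cov}, it suffices to treat the cuspidal part $M$ of $(U\otimes\cW^+)^N$. Put $\pi=\pi_0G$ and $\Phi=\Phi_Q$, where we may assume that $\pi$ is a direct factor of $Q$.

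Choose a finite set of $G$-types that is stable under $N$ and under tensoring with representations of $\pi$, and that contains the types of $U^*$. Keeping only the cuspidal functions of these types, we obtain an $N$-stable submodule
\[
X=\bigoplus_\lambda U_\lambda\otimes X_\lambda\subset U\otimes\cW^+,\qquad X^N=M.
\]
Each $X_\lambda\subset\cW_\lambda^{\cusp}$ is bounded, and is stable under $B$ and under the idempotents of the components $Z_\psi$. It is finitely generated by Proposition~\ref{prop:trace}.

Let $\cN\subset\Phi\otimes M$ be a submodule, and let $\cN^\sharp$ be the largest $B$-submodule contained in $\cN$. Define $C_\lambda(F,\psi)$ from $\cN^\sharp$ as in \S\ref{s:generic}. Let $\bar C_\lambda(F,\psi)\subset\Phi(F)\otimes U_\lambda$ consist of the elements carried into $C_\lambda(F_1,\psi_1)$ by every $e\colon F\to F_1$ with $(F_1,\psi_1)$ large and $\psi_1e=\psi$.

By Proposition~\ref{prop:values}(b), $\bar C_\lambda=C_\lambda$ on large pairs. Moreover, membership in $\bar C_\lambda(F,\psi)$ can be tested in any one large extension $(F*F',\psi')$. Indeed, any $e$ as above extends to $F*F'$, since $\psi_1$ is surjective. The spaces $\bigoplus_\psi\bar C_\lambda(F,\psi)$ form a submodule $\bar C_\lambda$ of $\Phi\otimes\Phi_\pi\otimes U_\lambda$. It is finitely generated by Lemma~\ref{lem:length}.

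Let $\tilde\Psi\subset\Phi\otimes X$ be the image of $\bigoplus\bar C_\lambda\otimes X_\lambda$ under multiplication of functions. By Proposition~\ref{prop:values}(a), it consists of the elements all of whose instances take values in $\cN^\sharp(\varphi)$, at the dense points $\varphi$ of large components. So it is $N$-stable. The $B$-module $\Psi=\tilde\Psi^N$ is a quotient of $\tilde\Psi$ by the Reynolds operator, and is therefore finitely generated.

\emph{The module $\cN\cap\Psi$ is finitely generated.} The modules $\cN^\sharp\subset\Psi$ have the same values at dense points of large components. Apply Lemma~\ref{lem:extremal}(b,c), with $G'=G$, to generators of $\Psi$. This gives a non-zero ideal $\fa\subset B$ with $\fa\Psi\subset\cN^\sharp$, and $\fa\Psi$ is finitely generated. The module $\Psi/\fa\Psi$ is a quotient of $\bigoplus\bar C_\lambda\otimes(X_\lambda/\fa X_\lambda)$, which is noetherian by ($\ast$). The claim follows.

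\emph{The module $\cN/(\cN\cap\Psi)$ is finitely generated.} It embeds in $(\Phi\otimes X)/\tilde\Psi$, whose value on $F$ is
\[
\bigoplus_{\lambda,\psi}\big((\Phi(F)\otimes U_\lambda)/\bar C_\lambda(F,\psi)\big)\otimes X_\lambda(F)|_{Z_\psi}.
\]
The operator $D_\lambda$ acts on the $\lambda$-summands. Its kernel there is a quotient of $\Phi\otimes U_\lambda\otimes(X_\lambda\cap\ker D_\lambda)$, which is noetherian by Proposition~\ref{prop:closed}. So it suffices to show that the image of $\cN$ is killed by these operators.

Suppose not. Then there are $f\in\cN(F)$, a pair $(\lambda,\psi)$, and a linear form $\ell$ on $\Phi(F)\otimes U_\lambda$ killing $\bar C_\lambda(F,\psi)$, such that $f_1=\ell(f)|_{Z_\psi}$ has $D_\lambda f_1\ne0$. After adding variables, we may assume that $(F,\psi)$ is large.

Apply Proposition~\ref{prop:key} to the tuple formed by $f_1$ and all the coordinates of $f$ in $\cW(F)$. The substitutions in an admissible operator act on $\Phi(F)$ as the inclusion into $\Phi(F*F')$, and they commute with restriction to $Z_\psi$. So we obtain an admissible $\alpha$ with $B\cdot\alpha f\subset\cN$, and with $\alpha f_1\neq0$ on some component $\psi'$ extending $\psi$. In particular, $\alpha f\in\cN^\sharp$.

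Since $\psi$ is surjective, there is a retraction $e\colon F*F'\to F$ with $\psi e=\psi'$. By Proposition~\ref{prop:values}(b), $\ell\circ\Phi(e)$ kills the coefficients of $\alpha f$ on $Z_{\psi'}$. But applying it to those coefficients gives $\alpha f_1$, a contradiction.

Thus $\cN$ is finitely generated, and the induction is complete. \qed

\section{Identities of representations} \label{s:ident}

\subsection{Products of ideals}

\begin{proposition} \label{prop:product}
For $0\le i\le s$, let $G_i\subset\GL(\rho_i)$ be an irreducible reductive group, and put $\fp_i=\Id(\rho_i)$. Then the module $\bC[F]/\fp_0\cdots\fp_s$ is noetherian.
\end{proposition}

\begin{proof}
We use induction on the multiset of sizes of the $G_i$. A multiset is considered to decrease when one entry is replaced by finitely many smaller ones. This order is well founded.

Let $\fa_i\supset\fp_i$ be the ideal of elements that vanish at every $\varphi\in\Hom(F,G_i)$ with $\rho_i\varphi$ reducible. Consider the module of $\End(\rho_i)$-valued covariants, modulo those vanishing at all such $\varphi$. It contains $\bC[F]/\fa_i$. It is torsion, being killed by the determinants $\det(\tr(w_aw_b))$ of size $(\dim\rho_i)^2$. By Proposition~\ref{prop:devissage}, it has a finite filtration in which each graded piece is killed on the left by $\Id(\rho_i|_{G'})$, for some proper reductive $G'\subset G_i$. So $\fa_i$ contains a product of ideals of identities of irreducible groups of smaller size. By induction, $\bC[F]/\mathfrak{d}$ is noetherian, where
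\[
\mathfrak{d}=\bigcap_i\fp_0\cdots\fp_{i-1}\fa_i\fp_{i+1}\cdots\fp_s.
\]

Consider the group of all block upper triangular matrices with diagonal blocks in $G_0,\dots,G_s$. By the theorem of Lewin and Plotkin on triangular products \cite{Le,Vo}, its ideal of identities is $\fp_0\cdots\fp_s$. Evaluate $f\in\mathfrak{d}$ on this group. For each $i$, the element $f$ lies in the product of the $\fp_j$ with $j\ne i$. So $f$ vanishes on the matrices obtained by omitting any one block. It follows that only the upper right block of $f$ can be non-zero. It also follows that this block depends only on the diagonal and superdiagonal blocks of the variables, and is linear in each of the $s$ superdiagonal positions.

Put $G=\prod G_i$. The diagonal blocks define $\varphi\in\Hom(F,G)$, and the superdiagonal blocks define cocycles $u_i$ with values in $\sigma_i=\Hom(\rho_i,\rho_{i-1})$. Conjugation by the unipotent radical fixes the upper right block and changes the $u_i$ by coboundaries. Hence $\mathfrak{d}/\fp_0\cdots\fp_s$ embeds in the covariant module $\cW^G$ for the datum $\rho_0,\rho_s,\sigma_1,\dots,\sigma_s$. By the definition of $\fa_i$, its elements vanish whenever some $\rho_i\varphi$ is reducible.

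These elements are cuspidal. To see this, let $A$ be as in Definition~\ref{def:cusp}. We may assume that $N_G(A)$ is irreducible on every $\rho_i$. Let $i$ be the first index such that $A$ acts non-trivially on $\rho_i$. Then $\rho_i^A=0$. If $i=0$, the condition for $A$ is empty. If $i>0$, then $\sigma_i^A=0$, and the condition is again empty. So $\mathfrak{d}/\fp_0\cdots\fp_s$ is noetherian by Theorem~\ref{thm:cusp}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}} \label{ss:final}

Put $\Gamma=\Id(\GL_n)$, an ideal defined over $\mathbf{Q}$. For $K=\bC$, Proposition~\ref{prop:product} gives the ascending chain condition on fully invariant ideals containing $\Gamma^r$. For general $K$, a strictly ascending chain is witnessed by countably many elements. These are defined over a countable subfield, which embeds in $\bC$. So the chain condition holds over $K$.

A product of finitely generated fully invariant ideals is finitely generated. It therefore remains to show that $\Gamma$ is finitely generated. By the chain condition, $\Gamma=\Gamma_0+\Gamma^2$ for some finitely generated fully invariant ideal $\Gamma_0\subset\Gamma$. By the Amitsur--Levitzki theorem, we may assume that $\Gamma_0$ contains the standard polynomial of degree $2n$.

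For $F$ of finite rank, $K[F]/\Gamma_0(F)$ is then an affine algebra satisfying this identity. By Kaplansky's theorem, its primitive quotients embed in matrix algebras of size at most $n$ over extension fields, so $\Gamma(F)$ maps to zero in them. Thus $\Gamma(F)/\Gamma_0(F)$ lies in the Jacobson radical, which is nilpotent by the Razmyslov--Kemer--Braun theorem \cite{KKR}. This ideal equals its own square, so it is zero. Hence $\Gamma=\Gamma_0$. \qed

\end{document}
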